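\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Thermalization of driven spin systems on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider quantum spins on an infinite tree, driven by alternating Ising interactions and single-site kicks, with arbitrary disorder. We prove exponential mixing, and exponential relaxation to infinite temperature from every classical initial state. This holds for all non-degenerate parameters if the degree is large enough, and near the self-dual point in every degree $d\geq3$. Both statements survive all small local perturbations of the drive. Consequently, every non-amenable graph of bounded degree carries an open set of periodic, finite-range drives which thermalize and have no local integral of motion.
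\end{abstract}

\maketitle

\section{Motivations}

An interacting quantum system under a periodic drive is expected to absorb energy until it looks locally like a system at infinite temperature \cite{DR,LDM}. This is the simplest form of the ergodic hypothesis for many-body systems, since no conservation law is involved. It is not expected to hold without exception: in a strongly disordered chain, many-body localization should produce a complete set of quasi-local integrals of motion \cite{PPHA}. One therefore speaks of an ergodic \emph{phase}, meaning an open set of drives for which heating takes place.

Let us fix some notation. We put a spin $1/2$ on each vertex of a graph $G$, and write $X,Y,Z$ for the Pauli matrices. A \emph{Pauli string} $P$ is a tensor product of such matrices over a finite set $\supp P$, with the identity elsewhere. We write $|P|$ for the cardinality of $\supp P$. The Pauli strings span the local observables, and are orthonormal for the normalized trace $\tau$, which is the infinite temperature state. A state $\omega$ will be called \emph{classical} if it is a mixture of joint eigenstates of all the $Z_v$. For an evolution $(\Phi_t)_{t\geq0}$ of the observables, the questions are whether
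$$
\tau\big(Q\,\Phi_t(P)\big)\to0\quad\text{(mixing)},\qquad
\omega\big(\Phi_t(P)\big)\to0\quad\text{(thermalization)}
$$
as $t\to\infty$, for all Pauli strings $P\neq1$ and $Q$.

The standard testing ground is the kicked Ising model. One period consists of a kick $\cK$ followed by an interaction $\cI$,
\begin{equation}\label{e:model}
\cK=\bigotimes_v u_v,\qquad \cI=\exp\Big(-i\sum_{e=\{v,w\}}J_e\,Z_vZ_w\Big),
\end{equation}
where $u_v\in U(2)$ and the sum runs over the edges. The effect of a kick on $Z$ is measured by
$$
c_v=\tau(Z\,u_v^*Zu_v)\in[-1,1].
$$
For the usual choice $u_v=e^{-ib_vX}e^{-ih_vZ}$ one has $c_v=\cos2b_v$, whatever the longitudinal field $h_v$. The model is called \emph{self-dual} \cite{AWGG} when $c_v=0$ and $\cos2J_e=0$ for all $v$ and $e$. It can then be analysed exactly.

\begin{thm}\cite{BKP1}\label{t:BKP}
Consider the self-dual kicked Ising chain, with arbitrary longitudinal fields, started from a joint eigenstate of the $Z_v$. In the thermodynamic limit, the reduced state of any finite interval is maximally mixed after a finite time.
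\end{thm}

This computation has been extended to dual-unitary circuits \cite{BKP2}, and to analogous circuits on trees, including the self-dual kicked Ising model \cite{BPCP}. Convergence to $\tau$ is also known for certain Clifford cellular automata \cite{GUWZ}. All these results rest on algebraic identities, which an arbitrarily small perturbation destroys.

Whether the chaotic behaviour itself is stable is a question raised in particular by Kos, Bertini and Prosen \cite{KBP}. They developed a perturbation theory around dual-unitary circuits, which they justify for a class of circuits averaged over noise. Away from solvable points, the rigorous results we know are of a different nature. Some show that heating is \emph{slow} at high frequency \cite{ADHH}. Others give thermalization in a time-averaged sense, for typical initial states, under assumptions on the spectrum \cite{PC}. (We leave aside small perturbations of a lattice translation, which mix because all observables drift away, but are not generated by a local Hamiltonian.)

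To our knowledge, no open set of local periodic drives of a spin system has been proved to be mixing or thermalizing, on any infinite graph. In the one-particle theory, the first delocalized phase was obtained on the Bethe lattice \cite{Kl}. We will see that trees can play the same role for the many-body problem.

\section{Main result}

We perturb the model \eqref{e:model} by a general time-dependent interaction
$$
W(s)=\sum_Q w_Q(s)\,Q,\qquad s\in[0,1],
$$
where $Q$ runs over the Pauli strings and the $w_Q$ are real and piecewise continuous. Its size is measured, for $R>1$, by
$$
\norm{W}_R=\sup_{s,v}\sum_{Q:\ v\in\supp Q}|w_Q(s)|\,R^{|Q|}.
$$
No condition is put on the diameters of the supports. If $V$ is the time-one propagator of $W$, a period of the perturbed model is $U=V\cI\cK$. We allow all the data $u_v,J_e,W$ to change from one period to the next, and set
$$
\Phi_t(A)=U_1^*\cdots U_t^*\,A\,U_t\cdots U_1 .
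$$
The meaning of this formula in infinite volume is recalled in \S\ref{s:blips}.

\begin{thm}\label{t:main}
Let $G$ be a locally finite tree, or a disjoint union of such trees. Assume that one of the following conditions holds, with the same constants in all periods.
\begin{itemize}
\item[(a)] For some $\kappa_1,\kappa_2\in(0,\frac12]$ we have $|c_v|\leq1-\kappa_1$ and $|\cos2J_e|\leq1-\kappa_2$ for all $v,e$, and all degrees are at least
\begin{equation}\label{e:degree}
3+\frac{4}{\kappa_1\kappa_2}\log\frac{36}{\kappa_1^2\kappa_2}.
\end{equation}
\item[(b)] All degrees lie between $3$ and $D$, and $|c_v|\leq\eps_0$, $|\cos2J_e|\leq\eps_0$ for all $v,e$, where $\eps_0>0$ is a sufficiently small constant depending on $D$.
\end{itemize}
There are positive constants $R,\eps,C,\lambda$, depending only on $(\kappa_1,\kappa_2)$ or on $D$, with the following property. If $\norm{W}_R\leq\eps$ in all periods, then for all Pauli strings $P\neq1$ and $Q$, all classical states $\omega$ and all $t\geq0$,
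\begin{equation}\label{e:main}
\big|\omega\big(\Phi_t(P)\big)\big|\leq C^{|P|}e^{-\lambda t},\qquad
\big|\tau\big(Q\,\Phi_t(P)\big)\big|\leq C^{|P|+|Q|}e^{-\lambda t}.
\end{equation}
\end{thm}

The theorem is deterministic: it holds for every realization of the disorder. Case (b) is the stability of the self-dual point, on every Bethe lattice. Case (a) does not refer to any solvable point. Some non-degeneracy is necessary there, since $Z_v$ is conserved up to sign by $\cI\cK$ if $|c_v|=1$, and the spins do not interact if $|\cos2J_e|=1$ for all $e$.

Case (a) includes a weak transverse field $b$ with arbitrarily strong disorder, which is the regime where one looks for localization in a chain. For fixed $\kappa_2$ and large degree $d$, it shows that the system thermalizes as soon as $b$ exceeds a constant multiple of $\sqrt{\log d/d}$.

\begin{cor}\label{c:spectrum}
Under the assumptions of Theorem~\ref{t:main}, the reduced density matrix $\rho_\Lambda(t)$ of the state $\omega\circ\Phi_t$ on a finite set $\Lambda$ satisfies
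$$
\norm{\rho_\Lambda(t)-2^{-|\Lambda|}}_{\rm tr}\leq(1+3C)^{|\Lambda|}e^{-\lambda t}.
$$
If all periods are equal, the unitary operator induced by $\Phi_1$ on $L^2(\tau)$ has purely absolutely continuous spectrum on the orthogonal complement of the constants. In particular, every quasi-local integral of motion is a multiple of the identity.
\end{cor}

For a pure classical initial state, the entanglement entropy of any finite set thus tends to its maximal value. The result is not confined to trees. Recall that a graph is \emph{non-amenable} if the boundary of every finite set is at least a fixed multiple of its cardinality.

\begin{cor}\label{c:open}
Let $\Gamma$ be a connected non-amenable graph of bounded degree. There exist a time-periodic, two-body Hamiltonian $H_0(s)$ of finite range on $\Gamma$, and constants $R,\eps>0$, with the following property. For every periodic interaction $H_1$ with $\norm{H_1}_R\leq\eps$, the evolution generated by $H_0+H_1$ satisfies \eqref{e:main} and the conclusions of Corollary~\ref{c:spectrum}.
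\end{cor}

On finite graphs we obtain a weak form of the eigenstate thermalization hypothesis. It is a many-body counterpart of quantum ergodicity on large regular graphs \cite{ALM}.

\begin{cor}\label{c:ETH}
Let $U=\cI\cK$ act on a finite graph with $n$ vertices, whose degrees and parameters satisfy (a) or (b). Let $P\neq1$ be a Pauli string supported in a ball of radius $r$. Assume that the concentric ball of radius $r+T$ induces a tree, where $T\geq1$. Then, for every orthonormal eigenbasis $(\psi_j)$ of $U$ and every operator $A$ commuting with $U$,
$$
2^{-n}\sum_j|\langle\psi_j,P\psi_j\rangle|^2\leq\frac{C_1^{|P|}}{T},\qquad
|\tau(A^*P)|^2\leq\frac{C_1^{|P|}}{T}\,\tau(A^*A),
$$
where $C_1$ depends only on $(\kappa_1,\kappa_2)$ or on $D$.
\end{cor}

On a random regular graph one can take $T$ of order $\log n$ at most vertices.

Let us say what is not proved here. Corollary~\ref{c:ETH} concerns most eigenstates, not all of them. The constants in case (b) are very poor. Above all, the existence of an ergodic phase on $\Z^d$, and in particular near the self-dual chain of Theorem~\ref{t:BKP}, remains open. Our estimates pay a price proportional to the volume of an operator and recover it on its boundary, and this requires non-amenability.

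\section{Proof of the main result}

In \S\ref{s:blips} we split observables into diagonal and off-diagonal parts. The off-diagonal parts are damped by the neighbouring spins. This picture is familiar from the spin-boson problem \cite{Leg}, and was used for the kicked Ising chain in \cite{LSA}. In \S\ref{s:norms}--\ref{s:enda} we turn it into a contraction estimate for a suitable tensor norm, which proves case (a).

In small degree a single period does not give enough damping. We use instead a combinatorial uncertainty principle in space-time (\S\ref{s:UP}), which is applied in \S\ref{s:endb} to prove case (b). In both cases we count vertices having a unique neighbour in a given set, as in the theory of expander codes \cite{SS}. The corollaries are derived in \S\ref{s:cor}.

\subsection{Diagonal factors and blips}\label{s:blips}

Conjugation by $\cK$ or $\cI$ is well defined on local observables, and maps them to local observables. Conjugation by $V$ is defined by keeping the terms of $W$ supported in a finite set, and letting this set increase to $G$. For $\norm W_R<\infty$ the limit exists in norm on each quasi-local observable (see \cite[Thm.~6.2.4]{BR}; the same series expansion applies to time-dependent interactions). Truncation does not increase $\norm W_R$. It is therefore enough to prove \eqref{e:main} when each $W$ has finitely many terms, and we assume this from now on. All observables are then local.

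To compute $\Phi_t(P)$ we perform $t$ times the three operations
\begin{equation}\label{e:order}
A\mapsto V^*AV,\qquad A\mapsto\cI^*A\,\cI,\qquad A\mapsto\cK^*A\,\cK,
\end{equation}
in this order, beginning with the data of the last period. We have $V^*AV=A(1)$, where
\begin{equation}\label{e:ODE}
A'(s)=i[W(1-s),A(s)],\qquad A(0)=A .
\end{equation}

Let $\sigma^\pm=(X\pm iY)/2$ be the off-diagonal matrix units. We write a $2\times2$ matrix as
\begin{equation}\label{e:coord}
a=\alpha+\beta Z+\gamma_+\sigma^++\gamma_-\sigma^-,\qquad\text{and set}\qquad
[a]=|\beta|+|\gamma_+|+|\gamma_-| .
\end{equation}
In a tensor product, a site carrying an off-diagonal matrix is called a \emph{blip}. Consider a product with factors $\sigma^{s_v}$, $s_v=\pm1$, on a finite set $B$, and diagonal factors $f_w$ elsewhere. Looking at matrix elements in the eigenbasis of the $Z_v$, we see that only the edges with exactly one endpoint in $B$ contribute to the action of $\cI$. More precisely,
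\begin{equation}\label{e:Ising}
\cI^*\Big(\bigotimes_{v\in B}\sigma^{s_v}\otimes\bigotimes_{w\notin B}f_w\Big)\cI
=\bigotimes_{v\in B}\sigma^{s_v}\otimes\bigotimes_{w\notin B}e^{i\varphi_wZ}f_w,
\qquad \varphi_w=\sum_{v\in B,\ v\sim w}2s_vJ_{\{v,w\}} .
\end{equation}

\subsection{Definition of the norms}\label{s:norms}

Until the end of \S\ref{s:enda} we are in case (a). Put
$$
\rho=\sqrt{1-\kappa_1},\qquad \delta=\frac{\kappa_1\kappa_2}{4},\qquad \zeta=\frac{\delta\kappa_1}{9}.
$$
With this notation, \eqref{e:degree} says that the minimal degree $d$ satisfies
\begin{equation}\label{e:degree2}
e^{-\delta(d-3)}\leq\zeta .
\end{equation}
In the coordinates \eqref{e:coord} we define the following norms on $2\times2$ matrices:
\begin{align*}
\mu_s(a)&=\max_\pm|\alpha\pm\rho^{-1}\beta|+\delta|\beta|+s\zeta\,[a],\qquad 1\leq s\leq3,\\
\nu(a)&=\max_\pm|\alpha\pm\rho\beta|+\delta|\beta|+|\gamma_+|+|\gamma_-| .
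\end{align*}
They all equal $1$ on the identity. We will use repeatedly that $r\mapsto\max_\pm|\alpha\pm r\beta|$ is even and convex on $\mathbb R$, hence nondecreasing in $|r|$. Since $\rho^{-1}+\delta+3\zeta\leq2$, we have
\begin{equation}\label{e:traceless}
\mu_s(a)\leq2[a]\quad\text{if }\alpha=0,\qquad\qquad \mu_s(X),\ \mu_s(Y),\ \mu_s(Z)\leq2 .
\end{equation}

A product $\bigotimes_va_v$, with $a_v=1$ for all but finitely many $v$, is called \emph{admissible} if at least one factor is traceless. For $\mu$ one of the above norms, and $A$ a local observable with $\tau(A)=0$, we set
$$
N_\mu(A)=\inf\Big\{\sum_k\prod_v\mu(a_v^k)\ :\ A=\sum_k\bigotimes_va_v^k\Big\},
$$
where the infimum runs over finite sums of admissible products. We abbreviate $N_s=N_{\mu_s}$.

If $A$ is supported in a finite set $\Lambda$, the infimum may be restricted to products supported in $\Lambda$. Indeed, the normalized partial trace over the other sites does not increase $\prod_v\mu(a_v)$, and it annihilates any product with a traceless factor outside $\Lambda$. To bound a linear map between two of these norms, it suffices to bound it on admissible products.

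\subsection{Dephasing by the neighbours}\label{s:dephasing}

The first lemma shows that a phase as in \eqref{e:Ising} contracts a diagonal factor.

\begin{lem}\label{l:phase}
Let $f$ be a diagonal matrix and $\varphi\in\mathbb R$. Then
$$
\nu(f)\leq\mu_1(f),\qquad \nu(e^{i\varphi Z}f)\leq(1+\delta)\,\mu_1(f).
$$
If $|\cos\varphi|\leq1-\kappa_2$, then $\nu(e^{i\varphi Z}f)\leq(1-\delta)\,\mu_1(f)$.
\end{lem}

\begin{proof}
The first inequality is clear. Identify diagonal matrices with functions on $\{\pm1\}$, and let $M(\alpha+\beta Z)=\alpha+\rho\beta Z$. This is the Markov operator which flips the spin with probability $p=(1-\rho)/2$. We can write $f=Mg$ with $\norm g_\infty\leq\mu_1(f)$. For $s=\pm1$,
$$
\big(Me^{i\varphi Z}Mg\big)(s)=\big((1-p)^2e^{is\varphi}+p^2e^{-is\varphi}\big)\,g(s)+2p(1-p)\cos\varphi\;g(-s).
$$
Since $2p(1-p)=\kappa_1/2$, it follows that
$$
\norm{M(e^{i\varphi Z}f)}_\infty\leq\Big(1-\frac{\kappa_1}2(1-|\cos\varphi|)\Big)\mu_1(f).
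$$
The left side is the first term of $\nu(e^{i\varphi Z}f)$. The second term is at most $\delta\norm f_\infty\leq\delta\mu_1(f)$. We conclude using $\kappa_1\kappa_2/2=2\delta$.
\end{proof}

For a finite set $B$ of vertices, let $n_1$ be the number of vertices outside $B$ with exactly one neighbour in $B$, and $n_2$ the number of those with at least two.

\begin{lem}\label{l:count}
We have $n_1\geq(d-2)|B|$ and $n_2\leq|B|$.
\end{lem}

\begin{proof}
Let $e_0$ be the number of edges inside $B$, and $e_2\geq2n_2$ the number of edges from $B$ to the vertices counted by $n_2$. These edges form a forest, so $e_0+e_2\leq|B|+n_2$. This gives $n_2\leq|B|-e_0$, and then $e_2\leq2(|B|-e_0)$. Summing the degrees over $B$, we get $d|B|\leq2e_0+e_2+n_1\leq2|B|+n_1$.
\end{proof}

\begin{prop}\label{p:Ising}
For every traceless local $A$, we have $N_\nu(\cI^*A\,\cI)\leq N_1(A)$.
\end{prop}

\begin{proof}
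Split each factor of an admissible product into its diagonal part and multiples of $\sigma^+$ and $\sigma^-$. The norm $\mu_1$ is additive under this splitting, and the three parts of a traceless matrix are traceless. We may therefore restrict ourselves to an admissible product of the form appearing in \eqref{e:Ising}. Its image is admissible: either $B$ is empty and nothing changes, or a blip provides a traceless factor.

At a blip, $\nu(\sigma^\pm)=\zeta^{-1}\mu_1(\sigma^\pm)$. If $w\notin B$ has no neighbour in $B$, then $\varphi_w=0$. If it has exactly one, then $|\cos\varphi_w|\leq1-\kappa_2$. By Lemmas~\ref{l:phase} and~\ref{l:count}, the product of the norms is multiplied by at most
$$
\zeta^{-|B|}(1-\delta)^{n_1}(1+\delta)^{n_2}\leq\big(\zeta^{-1}e^{-\delta(d-3)}\big)^{|B|}.
$$
This is at most $1$ by \eqref{e:degree2}.
\end{proof}

\subsection{Contraction over one period}\label{s:enda}

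\subsubsection{The kick}

\begin{prop}\label{p:kick}
For every traceless local $A$, we have $N_3(\cK^*A\,\cK)\leq N_\nu(A)$.
\end{prop}

\begin{proof}
Conjugation by $\cK$ acts factor by factor and preserves traces. So it suffices to show that $\mu_3(u^*au)\leq\nu(a)$ for $u=u_v$. As $\nu$ is additive under the splitting used above, we can treat the three parts of $a$ separately.

The matrix $u^*Zu$ has diagonal part $c_vZ$ with $|c_v|\leq\rho^2$, and its off-diagonal entries have modulus at most $1$. Hence
$$
\mu_3\big(u^*(\alpha+\beta Z)u\big)\leq\max_\pm|\alpha\pm\rho\beta|+\big((\delta+3\zeta)(1-\kappa_1)+6\zeta\big)|\beta| .
$$
The coefficient of $|\beta|$ is at most $\delta-\delta\kappa_1+9\zeta=\delta$, as required.

The matrix $u^*\sigma^\pm u$ has $\alpha=0$, $|\beta|\leq\frac12$ and $|\gamma_+|+|\gamma_-|=1$. Its $\mu_3$-norm is thus at most $\frac12(\rho^{-1}+\delta+3\zeta)+3\zeta\leq1=\nu(\sigma^\pm)$.
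\end{proof}

\subsubsection{The perturbation}

We have gone from $N_1$ to the stronger norm $N_3$. Half of this margin absorbs the perturbation.

\begin{prop}\label{p:pert}
Let $R=2/\zeta$ and $\norm W_R\leq\zeta/2$. For every traceless local $A$, we have $N_2(V^*AV)\leq N_3(A)$.
\end{prop}

\begin{proof}
Fix a finite set $\Lambda$ supporting $A$ and all the terms of $W$. Let $2<r\leq3$, and let $a=\bigotimes_{v\in\Lambda}a_v$ be admissible, normalized by $\mu_r(a_v)=1$. In the Pauli basis, the coefficients of $a_v$ have $\ell^1$-norm at most $1+[a_v]\leq\zeta^{-1}$, and those of its traceless part have $\ell^1$-norm at most $[a_v]$.

Given a Pauli string $Q$, expand $\bigotimes_{v\in\supp Q}a_v$ into Pauli strings. The coefficients of the strings other than the identity have $\ell^1$-norm at most $\zeta^{-|Q|}\sum_{v\in\supp Q}[a_v]$. The commutator of $Q$ with such a string is either zero or, up to a phase, twice a Pauli string different from $1$ and supported in $\supp Q$. This writes $[Q,a]$ as a sum of admissible products, and \eqref{e:traceless} gives
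$$
N_r([Q,a])\leq2R^{|Q|}\sum_{v\in\supp Q}[a_v].
$$
Summing over $Q$, we get $N_r([W(s),a])\leq\zeta\sum_v[a_v]$ for every $s$. For small $h>0$, therefore,
$$
N_{r-h}\big(a+ih[W(s),a]\big)\leq\prod_v\big(1-h\zeta[a_v]\big)+h\zeta\sum_v[a_v]\leq1+O(h^2),
$$
with a constant depending only on $|\Lambda|$.

Let $A(s)$ solve \eqref{e:ODE}. The function $s\mapsto N_{3-s}(A(s))$ is continuous, and we have just shown that its upper right derivative is nonpositive. It is thus nonincreasing on $[0,1]$.
\end{proof}

\subsubsection{End of the proof in case (a)}

The other half of the margin gives the decay. We have $\mu_1\leq\mu_2$, and for a traceless matrix \eqref{e:traceless} yields
$$
\mu_1(a)=\mu_2(a)-\zeta[a]\leq(1-\zeta/2)\,\mu_2(a).
$$
Every admissible product has a traceless factor, so $N_1\leq(1-\zeta/2)N_2$. We now combine Propositions~\ref{p:pert}, \ref{p:Ising} and~\ref{p:kick} in the order \eqref{e:order}, and obtain $N_3(U^*AU)\leq(1-\zeta/2)N_3(A)$. By iteration,
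\begin{equation}\label{e:contraction}
N_3\big(\Phi_t(P)\big)\leq2^{|P|}(1-\zeta/2)^t .
\end{equation}

A joint eigenstate of the $Z_v$ evaluates each factor to $\alpha\pm\beta$, which has modulus at most $\mu_3(a)$. Hence $|\omega(A)|\leq N_3(A)$ for every classical state. Similarly $|\tau(a)|\leq\mu_3(a)$, and $|\tau(qa)|\leq\zeta^{-1}\mu_3(a)$ for $q=X,Y,Z$. Hence $|\tau(QA)|\leq\zeta^{-|Q|}N_3(A)$. Thus \eqref{e:contraction} implies \eqref{e:main}, with $C=\zeta^{-1}$ and $\lambda=\zeta/2$. \qed

\begin{rem}
Any pure product state is obtained from a classical one by single-site unitaries, which can be absorbed into the first kick. In case (a), the first bound in \eqref{e:main} therefore holds for every pure product state such that $|\omega(u_v^*Z_vu_v)|\leq1-\kappa_1$ for all $v$, where the $u_v$ are those of the first period. Note also that the geometry was used only through the inequality $n_1-n_2\geq(d-3)|B|$. The proof applies to any graph which satisfies it for a number $d$ as in \eqref{e:degree2}.
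\end{rem}

\subsection{An uncertainty principle in space-time}\label{s:UP}

We give $G\times\Z$ its product graph structure: the neighbours of $(v,j)$ are the points $(v,j\pm1)$ and the points $(w,j)$ with $w\sim v$. If $\cD\subset G\times\Z$, a point is called \emph{lonely} if it lies outside $\cD$ and has exactly one neighbour in $\cD$.

We will see that the blips of the self-dual dynamics leave no lonely point. Such a set cannot be small both in the past and in the future of a given time. The next proposition is the integrated form of this principle.

\begin{prop}\label{p:UP}
Let $G$ be a disjoint union of trees with all degrees at least $3$. If a finite set $\cD\subset G\times\Z$ has $\Delta$ lonely points, then $|\cD|\leq32\,\Delta$.
\end{prop}

\begin{proof}
We may assume that $G$ is a tree. Let $B_j=\{v:(v,j)\in\cD\}$. Fix $j$ and put $S=B_{j-1}\cup B_j$. Call $v\in S$ \emph{exposed} if some component $G_v$ of $G\setminus\{v\}$ is disjoint from $S$, and choose one such component for each exposed $v$.

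At least half of the points of $S$ are exposed. This is clear if $|S|\leq1$. Otherwise, consider the smallest subtree containing $S$. Its leaves belong to $S$, and they outnumber its vertices of degree at least $3$. On the other hand, every point of $S$ with degree at most $2$ in this subtree is exposed.

The sets $G_v$ are pairwise disjoint. Indeed, $G_v$ is connected and avoids $v'\in S$, so if it meets $G_{v'}$ it is contained in $G_{v'}$. By symmetry the two sets are then equal, and $v=v'$.

Let $v$ be exposed, and suppose that $G_v\times[j-4,j+3]$ contains no lonely point. Assume first that $v\in B_j$. We claim that for $0\leq k\leq4$ and $w\in G_v\cup\{v\}$,
\begin{equation}\label{e:front}
w\in B_{j+k}\ \text{ if }\operatorname{dist}(v,w)=k,\qquad
w\notin B_{j+k}\ \text{ if }\operatorname{dist}(v,w)>k .
\end{equation}
This is true for $k=0$. Suppose it holds up to some $k\leq3$, and let $w\in G_v$ be at distance at least $k+1$ from $v$. Neither $(w,j+k)$ nor $(w,j+k-1)$ lies in $\cD$; for $k=0$ we use here that $G_v$ avoids $B_{j-1}$. Moreover, $w$ has exactly one neighbour in $B_{j+k}$ if $\operatorname{dist}(v,w)=k+1$, and none otherwise. Since $(w,j+k)$ is not lonely, $w$ belongs to $B_{j+k+1}$ in the first case and does not in the second. This proves \eqref{e:front}.

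In particular $G_v$ contains at least $2^3=8$ points of $B_{j+4}$. If instead $v\in B_{j-1}$, the same argument with time reversed gives $8$ points of $B_{j-5}$ in $G_v$. Let $\Delta_j$ be the number of lonely points with time coordinate in $[j-4,j+3]$. By the disjointness of the $G_v$,
$$
|B_{j+4}|+|B_{j-5}|\geq8\big(\tfrac12|B_j|-\Delta_j\big).
$$
Summing over $j\in\Z$ gives $2|\cD|\geq4|\cD|-64\,\Delta$.
\end{proof}

\subsection{Applying the uncertainty principle near the self-dual point}\label{s:endb}

We turn to case (b). It is enough to treat the exactly self-dual parameters, with a general perturbation. Indeed, we can write $J_e=J_e^0+O(\eps_0)$ and $u_v=e^{-ik_v}u_v^0$, where $(J_e^0,u_v^0)$ are self-dual and $k_v$ is a traceless Hermitian matrix of norm $O(\eps_0)$. Then
$$
V\cI\cK=V\cdot e^{-i\sum(J_e-J^0_e)Z_vZ_w}\cdot e^{-i\sum\cI^0k_v(\cI^0)^*}\cdot\cI^0\cK^0 .
$$
Each term in the two exponents is supported in a ball of radius $1$. So the product of the first three factors is the propagator of an interaction of norm at most $3\norm W_R+C(D,R)\,\eps_0$. From now on $c_v=\cos2J_e=0$, and we truncate the new perturbation as in \S\ref{s:blips}.

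The blips of a Pauli string $P$ are the sites carrying $X$ or $Y$, and we denote their set by $B(P)$. Since $e^{2iJ_eZ}=\pm iZ$, formula \eqref{e:Ising} shows that $\cI^*P\,\cI$ is, up to sign, a Pauli string with the same blips. Outside $B(P)$, the symbols $1$ and $Z$ are exchanged exactly at the sites with an odd number of neighbours in $B(P)$.

The kick fixes $1$. It sends $Z$ to a combination of $X$ and $Y$, because $c_v=0$. It sends $X$ and $Y$ to combinations of $X,Y,Z$. Hence every string $P''$ occurring in $\cK^*\cI^*P\,\cI\cK$ obeys two rules.
\begin{itemize}
\item[(R1)] If $v\notin B(P)$, then $v\in B(P'')$ if and only if the number
$$
\mathbf 1\{P\text{ carries }Z\text{ at }v\}+\#\{w\in B(P):w\sim v\}
$$
is odd.
\item[(R2)] $P''$ carries $Z$ at $v$ if and only if $v\in B(P)\setminus B(P'')$.
\end{itemize}
All these strings $P''$ have the same support, and the kick acts on the span of $X,Y,Z$ by a rotation. Consequently
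\begin{equation}\label{e:exact}
\sum_{P''}\big|\tau(P''\,\cK^*\cI^*P\,\cI\cK)\big|\;2^{-|P''|}\leq1 .
\end{equation}

\subsubsection{Step 1: the cost of a fault}

Let $\operatorname{d}(P,P')$ be the number of sites at which two Pauli strings differ.

\begin{lem}\label{l:fault}
Let $R_0\geq1$ and $\norm W_{eR_0}\leq\frac14$. For every Pauli string $P$,
$$
\sum_{P'}|\tau(P'\,V^*PV)|\;R_0^{\operatorname{d}(P,P')}\leq2^{|P|}.
$$
\end{lem}

\begin{proof}
Write the solution of \eqref{e:ODE} with $A=P$ as $\sum a_{P'}(s)P'$, and set
$$
r(s)=R_0e^{1-s},\qquad \phi(s)=\sum_{P'}|a_{P'}(s)|\,r(s)^{\operatorname{d}(P,P')}.
$$
The commutator $[Q,P']$ vanishes unless the supports meet. When it does not vanish, it is up to a phase twice a string at distance at most $\operatorname{d}(P,P')+|Q|$ from $P$. The upper right derivative of $\phi$ is therefore at most
$$
\sum_{P'}|a_{P'}(s)|\,r(s)^{\operatorname{d}(P,P')}\Big(\tfrac12|P'|-\operatorname{d}(P,P')\Big)\leq\tfrac12|P|\,\phi(s),
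$$
since $|P'|\leq|P|+\operatorname{d}(P,P')$. Hence $\phi(1)\leq e^{|P|/2}$.
\end{proof}

We expand $\Phi_t(P)$, $t\geq1$, as a sum over paths of Pauli strings, as is done for noisy circuits in \cite{AGLLV}:
$$
P=P_0\to P_0'\to P_1\to P_1'\to\dots\to P_{t-1}'\to P_t .
$$
The step $P_j\to P_j'$ comes from the perturbation, and the step $P_j'\to P_{j+1}$ from the self-dual dynamics. The amplitude $m(\pi)$ of a path $\pi$ is the product of the $2t$ corresponding coefficients. We only consider paths with $m(\pi)\neq0$. They never contain the identity, because the trace is preserved. Let $F_j$ be the set of sites where $P_j$ and $P_j'$ differ, and put
$$
f(\pi)=\sum_{j=0}^{t-1}|F_j|,\qquad \ell(\pi)=\sum_{j=0}^t|P_j|\geq t .
$$
Summing over the strings from the last to the first, we get from \eqref{e:exact} and Lemma~\ref{l:fault}
\begin{equation}\label{e:paths}
\sum_\pi|m(\pi)|\;R_0^{f(\pi)}\,4^{-\ell(\pi)}\leq1 .
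\end{equation}

\subsubsection{Step 2: long paths need many faults}

\begin{lem}\label{l:length}
With $L=129(D+2)$, every path satisfies
$$
\ell(\pi)\leq L\,\big(f(\pi)+|P_0|+|B(P_t)|\big).
$$
\end{lem}

\begin{proof}
Put $B_j=B(P_j)$ for $0\leq j\leq t$, and reflect in time by setting $B_{2t-j}=B_j$. Let $\cD$ be the set of points $(v,j)$ with $0\leq j\leq2t$ and $v\in B_j$. We count its lonely points.

Let $1\leq j\leq t-1$ and $v\notin B_j$. Suppose that $v\notin F_{j-1}$, and that $v$ is at distance at least $2$ from $F_j$. By (R2), the string $P_j'$ carries $Z$ at $v$ exactly when $v\in B_{j-1}$. Rule (R1) then says that $(v,j)$ has an even number of neighbours in $\cD$, so this point is not lonely. For $j=0$ the same conclusion holds if $v\notin\supp P_0$ and $v$ is at distance at least $2$ from $F_0$. At time $-1$ the lonely points are the points $(v,-1)$ with $v\in B_0$.

There are thus at most $(D+2)f(\pi)+|P_0|$ lonely points before time $t$, and as many after it. A point $(v,t)$ has both or none of its two temporal neighbours in $\cD$, so it can be lonely only if $v$ is adjacent to $B_t$. Proposition~\ref{p:UP} gives
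$$
\sum_{j=0}^t|B_j|\leq|\cD|\leq32\Big(2(D+2)f(\pi)+2|P_0|+D|B_t|\Big).
$$
Finally, (R2) shows that $\supp P_{j+1}\subset B_{j+1}\cup B_j\cup F_j$. Hence $\ell(\pi)\leq|P_0|+f(\pi)+2\sum_{j=0}^t|B_j|$, and the lemma follows.
\end{proof}

We now choose $R_0=8^L$ and $R=eR_0$. By Lemma~\ref{l:length},
$$
2^t\leq8^{\ell(\pi)}4^{-\ell(\pi)}\leq R_0^{f(\pi)+|P|+|B(P_t)|}\,4^{-\ell(\pi)} .
$$
Inserting this into \eqref{e:paths}, and grouping the paths according to their last string, we obtain
$$
\sum_Q\big|\tau\big(Q\,\Phi_t(P)\big)\big|\;R_0^{-|B(Q)|}\leq R_0^{|P|}\,2^{-t}.
$$
A single term of this sum gives the second bound in \eqref{e:main}. A classical state vanishes on every string which has a blip, so the terms with $B(Q)=\emptyset$ give the first bound. This completes the proof of Theorem~\ref{t:main}. \qed

\subsection{Proof of the corollaries}\label{s:cor}

\begin{proof}[Proof of Corollary~\ref{c:spectrum}]
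The first statement follows from \eqref{e:main} and the expansion
$$
\rho_\Lambda(t)=2^{-|\Lambda|}\sum_{\supp P\subset\Lambda}\omega\big(\Phi_t(P)\big)\,P .
$$
In the periodic case, \eqref{e:main} shows that the spectral measure of each $P\neq1$ has exponentially decaying Fourier coefficients, so it is absolutely continuous. These vectors span the orthogonal complement of the constants.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:open}]
By a theorem of Whyte \cite[Thm.~6.1]{Wh}, the vertex set of $\Gamma$ can be partitioned into copies of the $4$-regular tree, whose edges join points at uniformly bounded distance in $\Gamma$. Let $G$ be the union of these trees. We take
$$
H_0(s)=\frac\pi2\sum_vX_v\ \ \text{ for }0\leq s<\tfrac12,\qquad
H_0(s)=\frac\pi2\sum_{\{v,w\}\text{ edge of }G}Z_vZ_w\ \ \text{ for }\tfrac12\leq s<1 .
$$
Its propagator $U^0(s',s)$ satisfies $U^0(1,0)=\cI\cK$, with self-dual parameters.

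The time-one propagator of $H_0+H_1$ is $V\cI\cK$, where $V$ is generated by
$$
W(s)=U^0(1,s)\,H_1(s)\,U^0(1,s)^* .
$$
The conjugate of a string $Q$ is supported within $G$-distance $1$ of $\supp Q$, hence on at most $5|Q|$ sites. Its Pauli coefficients have $\ell^2$-norm $1$, hence $\ell^1$-norm at most $2^{5|Q|}$. It follows that $\norm W_R\leq5\norm{H_1}_{(2R)^5}$, and Theorem~\ref{t:main}(b) applies with $D=4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:ETH}]
We use the usual time averaging of quantum ergodicity \cite{Ze}. For $0\leq t\leq T$, the operator $U^{-t}PU^t$ depends only on the ball of radius $r+T$. It can therefore be computed on the universal cover, where Theorem~\ref{t:main} applies. The average $\bar P=T^{-1}\sum_{t=0}^{T-1}U^{-t}PU^t$ thus satisfies
$$
\tau(\bar P^2)\leq\frac{2\,C^{2|P|}}{(1-e^{-\lambda})\,T}.
$$
We have $\langle\psi_j,P\psi_j\rangle=\langle\psi_j,\bar P\psi_j\rangle$ and $\tau(A^*P)=\tau(A^*\bar P)$. Both bounds now follow from the Cauchy--Schwarz inequality.
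\end{proof}

\end{document}
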